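\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\bG}{\mathbf G}\newcommand{\bJ}{\mathbf J}\newcommand{\bq}{\mathbf q}
\newcommand{\BS}{\mathbb S}\newcommand{\BZ}{\mathbb Z}\newcommand{\BR}{\mathbb R}
\newcommand{\CO}{\mathcal O}\newcommand{\tW}{\tilde W}
\newcommand{\s}{\sigma}\newcommand{\g}{\gamma}\newcommand{\al}{\alpha}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\de}{def}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\up}{up}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Affine Deligne--Lusztig varieties with arbitrary finite parts}
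\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
He, Nie and Yu proved that the $\s$-centralizer of $b$ acts transitively on the irreducible components of $X_w(b)$ when the finite part of $w$ is a $\s$-Coxeter element. We replace Coxeter elements by arbitrary elements of full $\s$-support. For every quasi-split group and every $b$, we count the orbits of components of virtual dimension in terms of Lakshmibai--Seshadri paths, and we show that their stabilizers are special parahoric subgroups. For cordial $w$ this accounts for all components. A weighted count holds for every $w$. No regularity is required of $w$ or of $b$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Irreducible components}
Let $\bG$ be a quasi-split connected reductive group over a non-archimedean local field $F$, with Frobenius $\s$ and Iwahori--Weyl group $\tW$. For $w\in\tW$ and $b\in\bG(\breve F)$, the $\s$-centralizer $\bJ_b(F)$ permutes the irreducible components of the affine Deligne--Lusztig variety $X_w(b)$. One would like to know the orbits and the stabilizers.

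For the varieties $X_\mu(b)$ in the affine Grassmannian, the orbits are counted by a weight multiplicity $\dim V_\mu(\lambda_b)$ of the dual group. This is the Chen--Zhu conjecture, proved in \cite{Ni,ZZ}. The stabilizers are determined in \cite{HZZ}. In the affine flag variety, explicit answers are known mainly in two situations.
\begin{itemize}
\item \emph{A single orbit.} He, Nie and Yu \cite{HNY} proved that if the finite part $\eta_\s(w)$ is a partial $\s$-Coxeter element, then $w$ is cordial and $\bJ_b(F)$ acts transitively. Transitivity was extended to positive Coxeter type in \cite{SSY} and to geometric Coxeter type in \cite{NSY}.
\item \emph{Regular Newton points.} Let $\bG$ be split and $w\in Wt^\mu W$, with $\mu$ deep in the dominant chamber compared with $\mu-\nu_b$. Schremmer \cite{Sc} counted the orbits by paths in the double Bruhat graph. Sadhukhan \cite{Sa} expressed the count through Demazure modules. His hypothesis for $w=xt^\mu$ is $\min_i\la\mu,\al_i\ra\ge3\la\mu-\nu_b,\rho\ra$, and for general $w$ it is stronger. It forces $\bJ_b$ to be a torus.
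\end{itemize}

\subsection{Main result}
Recall that $\dim X_w(b)$ is at most the virtual dimension $d_w(b)$. Let $B(\mu,b)$ be the set of Lakshmibai--Seshadri paths of shape $\mu$ and weight $\lambda_b$. In \S\ref{s:paths} we move each $\pi\in B(\mu,b)$ to a path $\pi^\natural$ whose weight has $\s$-average $\nu_b$, and we attach explicit operators $D_w$ and $U_{\pi^\natural}$ on $\BZ[W]$ to $w$ and $\pi^\natural$.

\begin{theorem}[See Theorem~\ref{main}]
Let $w\in Wt^\mu W$ be such that $\eta_\s(w)$ has full $\s$-support, and let $\kappa(b)=\kappa(w)$. Then
\begin{enumerate}
\item the number of $\bJ_b(F)$-orbits of irreducible components of $X_w(b)$ of dimension $d_w(b)$ is
\[N(w,b)=\sum_{\pi\in B(\mu,b)}\tr\bigl(D_w\,U_{\pi^\natural}\,\s\bigr);\]
\item the stabilizer of each such component is a special parahoric subgroup of $\bJ_b(F)$;
\item if $w$ is cordial, these are all the components, and $X_w(b)\ne\emptyset$ if and only if $N(w,b)>0$.
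\end{enumerate}
\end{theorem}

All the elements $xt^\mu$ with $x\in W$ and $\mu$ dominant are cordial \cite{He2}. Taking $x=w_0$ gives a new proof of the numerical Chen--Zhu conjecture. For regular $\mu$ and $x$ of full $\s$-support, we show that the transitivity theorem of \cite{HNY} holds only for $\s$-Coxeter $x$ (Corollary~\ref{converse}).

When $\dim X_w(b)<d_w(b)$, our result is weaker. We have no formula in terms of $B(\mu,b)$, only a weighted count of the top-dimensional components by alcove walks (Theorem~\ref{walks}). The weights are $1$ once $\mu$ satisfies a regularity bound independent of $b$ (Corollary~\ref{deep}). We do not extend the product decomposition of \cite{NSY}.

\subsection{Strategy}
In \S\ref{s:walks} we construct a trace on the affine Hecke algebra that counts closed alcove walks, and we show that its leading coefficient counts components. Such walks compute dimensions in \cite{GHKR,MST}.

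In \S\ref{s:lead} we fold a walk into a Weyl chamber, in the manner of \cite{KM}. The result is a path with $\de(b)$ non-integral corners. The passage from walks to paths follows \cite{GL,LP,LS}. The main point, proved in \S\ref{s:frac}, is that these corners can be slid to integral positions one at a time. This uses root operators with real exponents, as in \cite{Li,BBO}.

In \S\ref{s:stab} we show that a non-special stabilizer would produce a walk confined to a strip. We exclude this by computing a trace on an induced Steinberg module in two ways.

\section{Preliminaries}

\subsection{Reductive groups}
We follow the notation of \cite{HNY}. Thus $\Phi$ is the \'echelonnage root system, with Weyl group $W$, simple roots $\al_i$ for $i\in\BS$, and coroot lattice $Q^\vee$. Put $W_a=Q^\vee\rtimes W$. Everything below is read off from reduction trees, so we may assume that $\bG$ is adjoint. Then $\tW$ and $\s$ generate a group $\hat W$ of affine maps of $V=Q^\vee\otimes\BR$. The base alcove $\mathfrak a$ lies in the dominant chamber, and $t^\lambda$ is the translation by $\lambda$.

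A \emph{hyperplane} is a set $\{\al=k\}$ with $\al\in\Phi$ and $k\in\BZ$. For $L\subseteq\BS$, it is an \emph{$L$-hyperplane} if $\al\in\Phi_L$. These hyperplanes define the $L$-alcoves and an affine Weyl group $W_{a,L}$. For a $\s$-orbit $\CO\subseteq\BS$, let $\omega_\CO$ be the sum of its fundamental weights.

Write $w=xt^\mu y$, where $x,y\in W$, $\mu$ is dominant, and $t^\mu y$ is minimal in $Wt^\mu y$. Then $\eta_\s(w)=\s^{-1}(y)x$ and
\[d_w(b)=\tfrac12\bigl(\ell(w)+\ell(\eta_\s(w))-\de(b)-\la\nu_b,2\rho\ra\bigr).\]
We always assume $\kappa(b)=\kappa(w)$.

For $g=w'\s\in\tW\s$, let $[g]$ be the $\s$-conjugacy class of $\dot w'$. Let $\bar g$ be the linear part of $g$, $E_g$ the fixed space of $\bar g$, and $\nu_g\in E_g$ the Newton vector. The \emph{axis} of $g$ is $\{p: gp=p+\nu_g\}$.

Call $\phi\in\tW\s$ \emph{straight} if $\ell(\phi^n)=n\ell(\phi)$ for all $n\ge1$. There is a straight $\phi\in W_aw\s$ with $[\phi]=[b]$ \cite[Theorem 3.7]{He1}. For such $\phi$ we have $\dim E_\phi=\sharp(\BS/\la\s\ra)-\de(b)$ \cite{Ko}. The centralizer $Z(\phi)$ of $\phi$ in $W_a$ acts on $E_\phi$ through the relative Weyl group $W(\bJ_b)$.

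\subsection{Reduction trees}\label{s:tree}
We recall the following from \cite{HN,He1}; see also \cite[\S3]{HNY} and \cite[\S3]{HZZ}. A reduction tree of $w\s$ is built from length-preserving conjugations by simple reflections and from edges $g\rightharpoonup sg$ (type I) and $g\rightharpoonup sgs$ (type II), where $\ell(sgs)=\ell(g)-2$. Its end points can be taken of the form $u\phi$, where
\begin{itemize}
\item $\phi$ is straight and normalizes a set $J$ of affine simple reflections with $W_J$ finite;
\item $\phi$ is minimal in $W_J\phi$, and $J$ is the smallest $\phi$-stable set with $u\in W_J$.
\end{itemize}

\smallskip
(a) {\it The variety $X_w(b)$ is the disjoint union of locally closed pieces $X_{\underline p}$, indexed by the paths $\underline p$ of the tree whose end point $u\phi$ has $[\phi]=[b]$. The group $\bJ_b(F)$ is transitive on the components of $X_{\underline p}$, and their stabilizers are parahoric subgroups with Weyl group $W_J^\phi=W_J\cap Z(\phi)$. If $\underline p$ has $\ell_I(\underline p)$ edges of type I, then}
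\[\dim X_{\underline p}=\tfrac12\bigl(\ell(w)+\ell_I(\underline p)+\ell(u)-\la\nu_b,2\rho\ra\bigr).\]

For a top-dimensional component $Z$ of $X_w(b)$ coming from $\underline p$, put $\ind(Z)=[W(\bJ_b):W_J^\phi]$. The stabilizer of $Z$ is special exactly when $\ind(Z)=1$.

\subsection{Frames}
A \emph{frame} is a triple $(L,\g,p_0)$ such that
\begin{itemize}
\item $L\subseteq\BS$ is $\s$-stable and $\Phi_L$ vanishes on $\nu_b$;
\item $\g\in W_aw\s$ is $W_a$-conjugate to a straight element, and $\bar\g\in W_L\s$;
\item $p_0$ is a rational point on no $L$-hyperplane, and $\g p_0=p_0+\nu_b$.
\end{itemize}
The frame is \emph{minimal} if $\Phi_L$ vanishes on $E_\g$.

Let $c_\CO\in[0,1)$ be the fractional part of $\la\nu_b-\mu,\omega_\CO\ra$. Write $c_i=c_\CO$ for $i\in\CO$, and put $K=\{i:c_i\ne0\}$. The next lemma is a form of the usual reduction to superbasic elements.

\begin{lemma}\label{frame}
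Every straight $\phi\in W_aw\s$ with $[\phi]=[b]$ is $W$-conjugate to the element $\g$ of a minimal frame. For any minimal frame $(L,\g,p_0)$ the following hold.
\begin{enumerate}
\item Every $\g'\in W_aw\s$ with $\bar\g'\in W_L\s$ and $\nu_{\g'}=\nu_b$ is conjugate to $\g$ under $Q^\vee\rtimes W_L$.
\item We have $L=K$ and $\sharp(K/\la\s\ra)=\de(b)$. Each connected component of $K$ is of type $A$, and a power of $\s$ that stabilizes it fixes it pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
A hyperplane parallel to $\nu_\phi$ does not separate $\mathfrak a$ from $\phi^n\mathfrak a$ when $\phi^n$ is a translation. By straightness it does not separate $\mathfrak a$ from $\phi\mathfrak a$. Hence $\phi$ stabilizes the region containing $\mathfrak a$ cut out by these hyperplanes, and the axis of $\phi$ meets this region in a rational point $p_0$. Take $\zeta\in E_\phi$ generic and close to $\nu_\phi$. Conjugate by $W$ to make $\zeta$ dominant, and let $L=\{i:\la\zeta,\al_i\ra=0\}$. This gives a minimal frame.

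(1) Write $\g'\in t^\lambda W_L\g$ with $\lambda\in Q^\vee$. Equality of Newton vectors gives $\la\lambda,\omega_\CO\ra=0$ for $\CO\not\subseteq L$, so $\lambda\in Q_L^\vee+(1-\s)Q^\vee$. After conjugating by a translation, $\g'=n\g$ with $n\in W_{a,L}$.

Now work modulo the common kernel of $\Phi_L$. There $\g'$ has a fixed point $p$, and $p_0$ is the only fixed point of $\g$. After conjugating by $W_{a,L}$, the point $p$ lies in the closure of the $L$-alcove of $p_0$. So does $\g p=n^{-1}p$. Thus $\g p=p$, so $p=p_0$ and $n=1$.

(2) As $p_0$ is its only fixed point, $\g$ permutes transitively the nodes of each $\s$-orbit of affine Dynkin diagrams of $L$. So these diagrams are of type $\tilde A$, and their stabilizers act by rotations. This gives the last assertion.

For $\CO\not\subseteq L$ we have $\la\nu_b,\omega_\CO\ra=\la\g(0),\omega_\CO\ra$, so $c_\CO=0$. By (1) we may assume $\bar\g=s_{j_1}\cdots s_{j_k}\s$, with one letter from each orbit in $L$. For $\CO\subseteq L$, the number $\la\nu_b-\g(0),\omega_\CO\ra=\la\bar\g p_0-p_0,\omega_\CO\ra$ is then the value at $p_0$ of a root in $\Phi_L$. So $c_\CO\ne0$. Finally, $\dim E_\g=\sharp((\BS-L)/\la\s\ra)$.
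\end{proof}

Let $K^0$ be the union of one component from each $\s$-orbit of components of $K$. For $i\in K^0$, let $d_i$ be the size of its orbit.

\subsection{Paths and operators}\label{s:paths}
Give $W\mu=W/W_\mu$ the Bruhat order, with $\mu$ the least element. A \emph{path} is a piecewise linear map $\pi:[0,1]\to V$ with $\pi(0)=0$ whose successive velocities $\mu_1>\dots>\mu_n$ lie in $W\mu$.

A \emph{chain} for $\pi$ is a sequence of covers $v_0\gtrdot\dots\gtrdot v_m$ in $W$, called its \emph{labels}, with times $0=\tau_0\le\tau_1\le\dots\le\tau_{m+1}=1$, such that $\pi$ has velocity $v_k\mu$ on $(\tau_k,\tau_{k+1})$. Its $k$th \emph{step} has \emph{root} $\beta_k>0$, where $v_k=s_{\beta_k}v_{k-1}$, and \emph{residue} $\varrho_k=-\tau_k\la v_k\mu,\beta_k\ra\in\BR/\BZ$. By induction on $k$,
\begin{equation}\label{cong}
\pi(\tau)\equiv\tau v_k\mu+\sum_{l\le k}\varrho_l\beta_l^\vee\pmod{Q^\vee}\qquad(\tau_k\le\tau\le\tau_{k+1}).
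\end{equation}
The \emph{Lakshmibai--Seshadri paths} are those having a chain with all residues zero (cf.\ Lemma~\ref{indep}). Let $B(\mu,b)$ be the set of such paths with $\la\nu_b-\pi(1),\omega_\CO\ra=c_\CO$ for all $\CO$. For unramified $\bG$ it has $\dim V_\mu(\lambda_b)$ elements \cite{Li}.

Extend a path by $\pi(k+\tau)=\pi(k)+\s^k\pi(\tau)$. For $i\in K^0$, let $h_i=\la\pi,\al_i\ra$ on $[0,d_i]$. Suppose that $h_i$ decreases strictly on an interval $I\subseteq[k,k+1]$, which runs from its first passage at $\min h_i+r$ to its first passage at $\min h_i$. Define $e_i^r\pi$ by applying $\s^{-k}s_i\s^k$ to the velocity of $\pi$ on $I-k$.

For $\pi\in B(\mu,b)$, define $\pi^\natural$ by applying the operators $e_i^{c_i}$, for $i\in K^0$, \emph{in order of decreasing $c_i$}. Proposition~\ref{slide} shows that this is well defined. If $\de(b)=0$, then $\pi^\natural=\pi$.

We now define the operators on $\BZ[W]$. If $v\mu\le\mu'$, then $\{v'\ge v:v'\mu=\mu'\}$ has a least element $\up(v,\mu')$, by a theorem of Deodhar (see \cite[\S3]{LS}). For a path with velocities $\mu_1>\dots>\mu_n$, put
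\[U_\pi(v)=\up(\cdots\up(\up(v,\mu_n),\mu_{n-1})\cdots,\mu_1)\]
if $v\mu\le\mu_n$, and $U_\pi(v)=0$ otherwise.

For a simple reflection $s\in W$, put $D_s^+(v)=\min(v,vs)$ and $D_s^-=D_s^+-1$. Choose a reduced word $\eta_\s(w)=s_1\cdots s_k$. Let $\varepsilon_j$ be $+$ or $-$ according as right multiplication by $s_j$ lengthens or shortens $\s^{-1}(y^{-1})s_1\cdots s_{j-1}$. Put $D_w=D_{s_1}^{\varepsilon_1}\cdots D_{s_k}^{\varepsilon_k}$.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
Let $w\in\tW$ and $\kappa(b)=\kappa(w)$. Let $\Sigma$ be the set of irreducible components of $X_w(b)$ of dimension $d_w(b)$.
\begin{enumerate}
\item We have
\[\sum_{Z\in\bJ_b(F)\backslash\Sigma}\ind(Z)=N(w,b):=\sum_{\pi\in B(\mu,b)}\tr(D_wU_{\pi^\natural}\s).\]
In particular, $\dim X_w(b)=d_w(b)$ if and only if $N(w,b)>0$.
\item If $\supp_\s(\eta_\s(w))=\BS$, then every $Z\in\Sigma$ has a special stabilizer. Hence $\Sigma$ consists of $N(w,b)$ orbits.
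\end{enumerate}
\end{theorem}

If $w$ is cordial, then every nonempty $X_w(b)$ is equidimensional of dimension $d_w(b)$ \cite{MV}. This gives the last part of the theorem in the introduction.

\section{Closed walks}\label{s:walks}

\subsection{Walks}
Let $H$ be the Hecke algebra of $\hat W$ over $\BZ[\xi]$, with $T_s^2=1+\xi T_s$. Fix a frame $(L,\g,p_0)$. The \emph{positive side} of an $L$-hyperplane is the side not containing $p_0$. The positive side of $\{\al=k\}$ with $\al\in\Phi^+-\Phi_L$ is $\{\al>k\}$. This orientation depends only on $(L,p_0)$, and it is preserved by $\g$. We call it \emph{standard} if $L=\emptyset$.

On any bounded set, the orientation points away from a suitable distant alcove. So the formulas of the regular representation define a right $H$-module with basis $\mathbf e_a$, $a\in\hat W$. We have $\mathbf e_aT_s=\mathbf e_{as}+\xi\mathbf e_a$ if $a\mathfrak a$ is on the positive side of its $s$-wall, and $\mathbf e_aT_s=\mathbf e_{as}$ otherwise. Elements of length zero act by right multiplication.

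Expanding along a word gives a sum over \emph{walks}. Each step of a walk is at a hyperplane. It is either a crossing, of weight $1$, or a \emph{fold}, of weight $\xi$. A walk is \emph{closed} if it goes from some $a\in W_a$ to $\g a$. Rotating a word cyclically induces a bijection of closed walks.

\subsection{Labels}\label{s:labels}
The \emph{mirrors} are the sets $\{\al=\al(p_0)\}$ with $\al\in\Phi_L$. No mirror is a hyperplane or contains a point of $\tW\cdot0$. For $p$ on no mirror, let $u_p\in W_L$ be such that $u_p^{-1}(p-p_0)$ is $L$-dominant.

A generic segment $p+\tau\zeta$ from $\mathfrak a$ to $g\mathfrak a$ determines a reduced word of $g$. A walk for this word is a broken line $\delta(\tau)=a_\tau(p+\tau\zeta)$ with $a_\tau\in W_a$. Its \emph{label} at time $\tau$ is $v=u_{\delta(\tau)}^{-1}\bar a_\tau$. The \emph{folded line}
\[\delta^+(\tau)=p_0+u_{\delta(\tau)}^{-1}(\delta(\tau)-p_0)\]
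has velocity $v\zeta$.

At a fold or a mirror crossing, $v$ is replaced by $s_\beta v$ for some $\beta>0$ with $\la v\zeta,\beta\ra<0$. At a mirror crossing, $\beta$ is a simple root of $L$. Hence, if $z^{-1}\zeta$ is dominant, then $vz$ decreases strictly in the Bruhat order each time. In particular:

\smallskip
(a) {\it A walk for a reduced word has at most $\ell(w_0)$ folds.}
\smallskip

\noindent This holds for every reduced word, as it is a bound on the degrees of the coefficients of $\mathbf e_aT_g$.

\begin{lemma}\label{end}
Let $u\phi$ be an end point as in \S\ref{s:tree}. If there is a closed walk for $u\cdot\phi$, then $[\phi]=[b]$ and the walk has no fold in its $\phi$-part.
\end{lemma}

\begin{proof}
For $s\in J$ we have $T_sT_\phi=T_\phi T_{s'}$ with $s'\in J$, and $\mathbf e_{as}=\mathbf e_aT_s^{\pm1}$. So the set of cosets $a'W_J$ that meet the support of $\mathbf e_aT_\phi$ depends only on $aW_J$.

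Given a closed walk from $a$, we can therefore find a walk for $\phi^n$ that passes successively through $aW_J,\g aW_J,\dots,\g^naW_J$. For $n>\ell(w_0)$, one of its $n$ parts has no fold, by (a). Thus $a^{-1}\g a\in W_J\phi$, and so $[\phi]=[b]$. The $\phi$-part of the closed walk joins $aW_J$ to $aW_J\phi$. These cosets are at distance $\ell(\phi)$, so this part has no fold.
\end{proof}

\subsection{The trace}
Let the frame be minimal. The group $\Lambda=Z(\g)\cap(Q^\vee\rtimes W_K)$ is the kernel of $Z(\g)\to W(\bJ_b)$, and it preserves the orientation. For $g\in W_aw\s$, let $\psi(T_g)$ be the sum of the weights of the closed walks for a reduced word of $g$, taken modulo $\Lambda$. The sum is finite, since such a walk has $\ell(a^{-1}\g a)\le\ell(g)$. Extend $\psi$ linearly. By rotation, $\psi(T_sh)=\psi(hT_s)$.

\begin{theorem}\label{walks}
For all $w$ and $b$,
\[\dim X_w(b)=\tfrac12\bigl(\ell(w)+\deg\psi(T_{w\s})-\la\nu_b,2\rho\ra\bigr),\]
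where $\dim\emptyset=\deg0=-\infty$. The leading coefficient of $\psi(T_{w\s})$ is $\sum\ind(Z)$, summed over the $\bJ_b(F)$-orbits of top-dimensional components $Z$.
\end{theorem}

\begin{proof}
We have $\psi(T_{w\s})=\sum_{\underline p}\xi^{\ell_I(\underline p)}\psi(T_{u\phi})$. By \S\ref{s:tree}(a) and Lemma~\ref{end}, it suffices to show that for $[\phi]=[b]$ the coefficient of $\xi^{\ell(u)}$ in $\psi(T_{u\phi})$ is $[W(\bJ_b):W_J^\phi]$.

This coefficient counts the $\Lambda$-orbits of elements $a$ such that $\g a=a\phi$ and $a\mathfrak a$ is on the positive side of its $s$-wall for all $s\in\supp(u)$. The map $a\mapsto\g a\phi^{-1}$ carries positivity at $s\in J$ to positivity at $\phi s\phi^{-1}$. So we may impose the condition for all $s\in J$.

By Lemma~\ref{frame}, the solutions of $\g a=a\phi$ form a torsor under $Z(\phi)$. If $a$ is a solution, then $aW_J$ contains exactly one element that is positive at all $s\in J$. It is fixed by the map above, so it lies in $aW_J^\phi$. Hence we are counting $\Lambda\backslash aZ(\phi)/W_J^\phi$, which has the required size.
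\end{proof}

\section{Fractional root operators}\label{s:frac}

\subsection{Parameters}\label{s:param}
Number a component of $K^0$ as $1,\dots,n-1$, and put $c_0=c_n=0$. The vector $\nu_b$ is the $\s$-average of $\lambda+\sum_{i\in K^0}c_i\al_i^\vee$ for some $\lambda\in\mu+Q^\vee$, and $\Phi_K$ vanishes on it. Thus $c_{i-1}+c_{i+1}\equiv2c_i\pmod\BZ$. So $c_i\equiv ic_1$, and $c_1,\dots,c_{n-1}$ are distinct, because they are nonzero.

Let $r=(r_i)_{i\in K^0}$ move from $0$ to $c$, raising one coordinate at a time in order of decreasing $c_i$. We consider only these $r$.

\smallskip
(a) {\it Let $N$ be a set of neighbours of $i$ in $K^0$ and $r_N=\sum_{j\in N}r_j$. Suppose that $r_i>0$, or that $i$ is about to be raised and $r_N>0$. Then $r_i-r_N\notin\BZ$.}
\smallskip

If $r_N$ has at most one nonzero term, this follows from the order of raising. Suppose that it has two. If $i$ is being raised, both neighbours have larger $c_j$, so $r_N=1+2c_i$ and $1<r_N-r_i<2$. If $i$ has been raised, then $r_N-r_i\equiv c_i-\epsilon$, where $\epsilon=\sum_{j\in N}(c_j-r_j)$ satisfies $0\le\epsilon<c_i$. This proves (a).

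\subsection{Chains of type $r$}\label{s:type}
Extend chains to all times by applying powers of $\s$, as for paths. A chain has \emph{type $r$} if the following conditions hold.
\begin{itemize}
\item For each $i\in K^0$ with $r_i>0$, one step is \emph{marked}. Its root lies in the $\s$-orbit of $\al_i$, and its residue is $r_i$. Its copy in $[0,d_i]$ with root $\al_i$ is called the \emph{$i$-step}.
\item The $i$-step occurs at a minimum of $h_i$.
\item All unmarked steps have residue $0$.
\end{itemize}
Let $B_r$ be the set of paths that have a chain of type $r$ and satisfy $\la\nu_b-\pi(1),\omega_\CO\ra=c_\CO-r_\CO$ for all $\CO$. Here $r_\CO=r_i$ for $i\in\CO\cap K^0$, and $r_\CO=0$ outside $K$. Thus $B_0=B(\mu,b)$.

A \emph{place} is a time $\tau\in[0,d_i]$ together with a label $v$ that occurs at that time. It is \emph{$i$-critical} if $\tau\la v\mu,\al_i\ra\in\BZ$. This includes the places at integer times, those of slope zero, and those next to an unmarked step with root $\al_i$. By \eqref{cong}:

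\smallskip
(a) {\it The value of $h_i$ at an $i$-critical place, minus its value at the $i$-step, is congruent to $r_i-r_N$ if the place comes later, and to $r_N-r_i$ if it comes earlier. Here $N$ is the set of neighbours whose marked steps lie in between.}
\smallskip

Let $\sgn_i(v)$ be the sign of the root $v^{-1}\al_i$. By the lifting property of the Bruhat order, a cover can change $\sgn_i$ from $-$ to $+$ only if its root is $\al_i$. So between consecutive critical places or $i$-steps, $h_i$ first increases and then decreases. We obtain:

\smallskip
(b) {\it The minimum of $h_i$ is attained at a critical place or at the $i$-step. A place before the $i$-step that is lower than all earlier critical places has $\sgn_i=-$ and negative slope. The symmetric statement holds after the $i$-step.}
\smallskip

By (a) and \S\ref{s:param}(a), in a chain of type $r$ all $i$-critical places are strictly higher than the $i$-step.

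We shall \emph{slide} steps as follows. Suppose that a step with root $\al_i$ is preceded by a stretch of places with $\sgn_i=-$, which passes no integer time and no marked step of a neighbour of $i$. Move the step to the start of the stretch, and replace each label $v$ in between by $s_iv$. The result is again a chain, by the lifting property. The other steps keep their residues, and marked steps keep their roots. By \eqref{cong}, the residue of the moved step increases by the drop of $h_i$ along the stretch. Likewise a step can be slid forwards through places with $\sgn_i=+$.

\smallskip
(c) {\it Let $i,j$ be neighbours, in a chain of type $r$. The $j$-step cannot be followed, at the same time, by a step with root $\al_i$ such that $\sgn_i=-$ from just before the $j$-step until that step. In particular, by (b), the $i$-step and the $j$-step occur at different times.}
\smallskip

Otherwise we may assume that no marked step of a neighbour of $i$ lies in between. Slide the later step backwards until the two are consecutive, say $v\gtrdot s_jv\gtrdot s_is_jv$. The path and the type are unchanged. We have $\sgn_i(v)=-$, and $\sgn_j(s_is_jv)=+$ by (b). But $(s_is_jv)^{-1}\al_j=v^{-1}\al_i$. This contradiction proves (c).

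\begin{lemma}\label{indep}
If one chain for $\pi$ has type $r$, then every chain for $\pi$ has type $r$.
\end{lemma}

\begin{proof}
Steps at times $0$ and $1$ have residue zero. So do steps that do not change the velocity. Fix a time $\tau\in(0,1)$ at which the velocity changes. By adding steps of the latter kind, we may regard the steps at time $\tau$ as a maximal chain in a fixed Bruhat interval, running from the top of one coset of $W_\mu$ to the bottom of another. Any two such chains are related by exchanging the two sides of intervals of length two, by shellability \cite[\S2.7]{BB}. We show that an exchange preserves the residue conditions.

A step has residue zero exactly when its reflection fixes $\tau v\mu$ modulo $Q^\vee$. Suppose that both steps on one side have residue zero. By \cite[Theorem 1.4]{Dy1}, the reflections on the other side lie in the group generated by those on the first. So their residues are zero too.

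Now let one of the steps be marked, with root $\al_j$. By (c), the marked roots at time $\tau$ are pairwise orthogonal. So $\tau\la v\mu,\al_j\ra\notin\BZ$ for every label at time $\tau$, and no other step at that time has root $\al_j$. As $\la\pi,\al_j\ra$ has a minimum at $\tau$, the sign $\sgn_j$ is $-$ before the marked step and $+$ after it. If the interval is $[v',v]$, its middle elements are therefore $s_jv$ and $s_jv'$. The exchange slides the marked step past the other step, which preserves both residues.
\end{proof}

\begin{proposition}\label{slide}
The map $\pi\mapsto\pi^\natural$ is well defined, and it is a bijection from $B(\mu,b)$ to $B_c$.
\end{proposition}

\begin{proof}
We show that $e_i^{c_i}$ is a bijection between the sets $B_r$ before and after raising $r_i$. Let $r_i=0$ and $\pi\in B_r$. Then
\[h_i(d_i)=-2c_i+\sum_{j\text{ a neighbour of }i}(c_j-r_j)<0.\]
So the first minimum of $h_i$ is at a positive time.

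By Lemma~\ref{indep}, we may use a chain of minimal coset representatives with no steps at times $0$ and $1$. For such labels, $\sgn_i=-$ exactly when the slope is negative. If the first minimum is at an integer time, append a step with root $\al_i$ at the end of the preceding unit interval. Otherwise there is a step with root $\al_i$ at that time, and we take the first one. In both cases call it the $i$-step. By (c), no marked step of a neighbour precedes it at the same time.

Now slide the $i$-step backwards continuously, so that $r_i$ increases. By (a) and \S\ref{s:param}(a), the critical places at earlier times are higher than the $i$-step by a margin that is uniform for $0\le r_i\le c_i$. So (b) lets the slide continue until $r_i=c_i$, unless it meets the marked step of a neighbour. The $i$-step stays at the minimum of $h_i$.

For a neighbour $j$ with $r_j>0$, the condition that the $j$-step is at a minimum of $h_j$ is closed in $r_i$. It is also open. Indeed, by (b) the only competitors are $j$-critical places, and by (a) their heights relative to the $j$-step stay away from $\BZ$. So the chain has type $r$ throughout, and (c) shows that no meeting occurs. The effect on $\pi$ is $e_i^{c_i}$.

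Conversely, starting from $r_i=c_i$, slide the $i$-step forwards. The same argument applies as long as $r_i>0$, and we pass to the limit $r_i=0$. The uniform margin shows that the limiting step is at the first minimum of $h_i$. So the two operations are inverse to each other.
\end{proof}

\section{The leading coefficient}\label{s:lead}

\subsection{Ordered chains}
Fix $p\in\mathfrak a$ generic and very close to $0$, and use the segment $p+\tau\mu$ for $t^\mu$. Order the positive roots $\theta$ by increasing $\la\mu,\theta\ra/\la p,\theta\ra$. Break ties so as to obtain a reflection order; the roots orthogonal to $\mu$ come first. For fixed $\tau_0$, the segment meets the sets $\{\theta=\tau_0\la\mu,\theta\ra\}$ with $\la\mu,\theta\ra>0$ in this order.

Write the steps of a chain as $v_k=v_{k-1}s_{\theta_k}$ with $\theta_k>0$. The chain is \emph{ordered} if it has no step at time $0$, all $\la\mu,\theta_k\ra$ are positive, and the $\theta_k$ increase among steps at the same time. The following is essentially in \cite{LS}.

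\begin{lemma}\label{ordered}
A path $\pi$ has an ordered chain from $v$ to $v'$ if and only if $v=U_\pi(v')$. The chain is then unique.
\end{lemma}

\begin{proof}
It suffices to treat a single time. By \cite{Dy2}, every Bruhat interval $[v',v]$ has a unique maximal chain whose roots $\theta_k$ increase from the top. Put $v_1=\up(v',v\mu)$. The increasing chain from $v_1$ to $v'$ does not begin inside $v_1W_\mu$, so it uses no root orthogonal to $\mu$. The increasing chain from $v$ to $v_1$ uses only such roots. Their concatenation is the increasing chain from $v$ to $v'$. It avoids the roots orthogonal to $\mu$ exactly when $v=v_1$.
\end{proof}

\subsection{Walks for a translation}\label{s:transl}
An element $a\in\tW$ has a \emph{vertex} $\lambda=a(0)$ and a label $u_\lambda^{-1}\bar a$. Consider, for any frame, a walk for $t^\mu$ from vertex $\lambda\in Q^\vee$ with label $v$ to vertex $\g\lambda$ with label $v'$. Let $\al_{j_1},\dots,\al_{j_m}$ be the roots of its mirror crossings. Since $u_{\g\lambda}=\bar\g u_\lambda\s^{-1}$, we have
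\begin{equation}\label{mono}
s_{j_1}\cdots s_{j_m}\s=u_\lambda^{-1}\bar\g u_\lambda.
\end{equation}
Comparing fixed spaces, we see that the $j_k$ meet at least $\de(b)$ orbits. By \S\ref{s:labels}, the walk has at most $\ell(v)-\ell(v')-\de(b)$ folds. Call it \emph{full} if equality holds.

\begin{proposition}\label{full}
For a minimal frame, the number of $\Lambda$-orbits of full walks with labels $v,v'$ and arbitrary $\lambda$ is $\sharp\{\pi\in B_c:U_\pi(v')=v\}$.
\end{proposition}

\begin{proof}
In a full walk, every change of label is a cover, and there is one mirror crossing for each orbit in $K$. Let $p\to0$. The folded line tends to $p_0+p_1+\pi$ for a vector $p_1$ and a path $\pi$, and the labels form an ordered chain for $\pi$. Folds have residue zero, since they occur at hyperplanes. Mark the mirror crossings.

The end points give $\pi(1)=\nu_b+\s p_1-p_1$. So the marked steps have residues $c_i$, by \eqref{cong}. Also
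\[p_1+\pi(k+\tau)=k\nu_b+\s^k(p_1+\pi(\tau))\]
is $K$-dominant, and $\al_i$ vanishes on it at the $i$-step. Hence $\pi\in B_c$, and $U_\pi(v')=v$ by Lemma~\ref{ordered}.

Conversely, let $\pi\in B_c$ with $U_\pi(v')=v$. Its ordered chain has type $c$ by Lemma~\ref{indep}. Choose $p_1$ with $\pi(1)=\nu_b+\s p_1-p_1$ and $\la p_1,\al_i\ra=-\min h_i$ for $i\in K^0$. This determines $p_1$ modulo $E_\g$, and $p_1+\pi$ is $K$-dominant.

Unfold at the marked steps, with roots $\al_{j_1},\dots,\al_{j_m}$. That is, put $\delta_0=s_{j_1}\cdots s_{j_k}(p_1+\pi)-p_1$ after the $k$th of them. All the remaining steps have residue zero, so $\delta_0(1)\in\mu+Q^\vee$. Hence
\[\g'(p')=s_{j_1}\cdots s_{j_m}\s(p'+p_1)+\nu_b-p_1\]
defines an element of $W_aw\s$. It has $\g'(0)=\delta_0(1)$, and its axis is $-p_1+E_\g$.

By \eqref{mono}, a walk that gives our chain starts at $gv$, where $g=t^\lambda u_\lambda\in Q^\vee\rtimes W_K$ satisfies $g\g'g^{-1}=\g$. The walk is determined by $g$. By Lemma~\ref{frame}(1), these $g$ form exactly one $\Lambda$-orbit.

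It remains to see that such a $g$ gives a walk. It sends $-p_1$ into $p_0+E_\g$, so we may choose $p_1$ with $g(-p_1)=p_0$. Follow the segment $p+\tau\mu$, placed so as to start at $p_0+p_1+vp$, and reflect it at every step of the ordered chain. This broken line is close to $p_0+p_1+\pi$, and its marked corners lie on mirrors. For $j\in K$, the function $\al_j-\al_j(p_0)$ on it has local minima only at the marked corner with root $\al_j$ or near critical places. At the latter it is positive, by \S\ref{s:type}. So the line meets the mirrors only at the marked corners. Unfolding these corners and applying $\bar g$ about $p_0$ gives a broken line that turns only at hyperplanes, always on their positive side. This is the required full walk.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(1)}\label{s:proof1}
We have $T_w=T_xT_{t^\mu}T_{y^{-1}}^{-1}$. By the choice of the signs, $T_{\s^{-1}(y^{-1})}^{-1}T_x=T_{s_1}^{\varepsilon_11}\cdots T_{s_k}^{\varepsilon_k1}$, where $k=\ell(\eta_\s(w))$. Thus
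\[\psi(T_{w\s})=\psi\bigl(T_{s_1}^{\varepsilon_11}\cdots T_{s_k}^{\varepsilon_k1}\,T_{t^\mu}T_\s\bigr).\]

For a simple reflection $s\in W$, the operator $T_s$ preserves the vertex. It sends the label $v$ to $vs+\xi v$ if $vs>v$, and to $vs$ otherwise. So its entry from $v$ to $v'$ has degree at most $1+\ell(v)-\ell(v')$, and the coefficient in that degree is the coefficient of $v$ in $D_s^+(v')$. The same holds for $T_s^{-1}=T_s-\xi$ and $D_s^-$.

A walk from vertex $\lambda$ and label $v$ closes up exactly when it reaches vertex $\g\lambda$ and label $\s(v)$ before the letter $\s$. By Propositions~\ref{full} and~\ref{slide}, $\psi(T_{w\s})$ has degree at most $k-\de(b)$, and its coefficient in that degree is $N(w,b)$. Now apply Theorem~\ref{walks}. \qed

\section{Stabilizers}\label{s:stab}

\subsection{Walks confined to a strip}

\begin{proposition}\label{strip}
Suppose that $X_w(b)$ has a top-dimensional component $Z$ with $\ind(Z)>1$. Then there are a frame $(L,\g,p_0)$ and a $\s$-orbit $L_1$ of components of $L$ such that
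\begin{enumerate}
\item $\sharp(L/\la\s\ra)=\de(b)+1$, and $\Phi_{L-L_1}$ vanishes on $E_\g$;
\item every reduced word of $w\s$ has a closed walk with $\deg\psi(T_{w\s})$ folds and no step at an $L_1$-hyperplane.
\end{enumerate}
Here $\psi$ is still the trace attached to a minimal frame.
\end{proposition}

\begin{proof}
Let $Z$ come from the reduction path $\underline p$ with end point $u\phi$. Let $\Phi_J$ be the set of gradients of the affine roots of $W_J$. They vanish on $\nu_\phi$, and $W_J^\phi$ is transitive on the chambers that they cut out in $E_\phi$.

Suppose that the roots vanishing on $\nu_\phi$ cut out the same chambers. An element of $Z(\phi)$ that preserves a chamber fixes $\nu_\phi$ and a vector in that chamber. Its linear part is then a product of reflections that are trivial on $E_\phi$. This would give $\ind(Z)=1$.

So some root vanishing on $\nu_\phi$ cuts out a subspace $E'\subset E_\phi$ of codimension one on which no element of $\Phi_J$ vanishes identically. Take $\zeta\in E'$ generic and close to $\nu_\phi$. After applying $W_J^\phi$, the gradients of the simple affine roots in $J$ are positive on $\zeta$. Choose $a\in W$ with $a\zeta$ dominant, and put $L=\{i:\la a\zeta,\al_i\ra=0\}$ and $\g=a\phi a^{-1}$. As in the proof of Lemma~\ref{frame}, we get a frame with $p_0$ in the $L$-alcove containing $a\mathfrak a$. The fixed space of $\bar\g$ in the span of $\Phi_L^\vee$ is a line. Let $L_1$ be the orbit of components that carries it. Then (1) holds.

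Let $A_1$ be the $L_1$-alcove containing $p_0$. The element $\g$ has more than one orbit on the walls of $A_1$, so each orbit generates a finite group. Call a closed walk \emph{maximal} if it has the largest number of folds among the closed walks for its word. We claim:

\smallskip
(a) {\it A maximal closed walk that starts in $A_1$ has no step at an $L_1$-hyperplane.}
\smallskip

Write each alcove of the walk as $nA$, with $n\in W_{a,L_1}$ and $A\subset A_1$. The group $W_{a,L_1}$ preserves the orientation of all the other hyperplanes. So a step at one of those affects only $A$, by a rule independent of $n$. The steps at $L_1$-hyperplanes spell a word $s'_1\cdots s'_m$ in the walls of $A_1$. They move $n$ from $1$ to $1$ by the rule for multiplying in the Hecke algebra of $W_{a,L_1}$.

Suppose $m>0$. The number of folds among these steps is at most the degree of the coefficient $f$ of $T_{s'_1}$ in $T_{s'_2}\cdots T_{s'_m}$. Let $n_0$ be the longest element of the group generated by the $\g$-orbit of $s'_1$. The coefficient of $T_{n_0}$ in $T_{n_0}T_{s'_1}^2$ is $1+\xi^2$. By positivity, its coefficient in $T_{n_0}T_{s'_1}\cdots T_{s'_m}$ has degree at least $\deg f+2$. Since $n_0$ commutes with $\g$, moving $n$ from $n_0$ to $n_0$ instead gives a closed walk with more folds. This proves (a).

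Call a word \emph{good} if it has a maximal closed walk starting in $A_1$. This depends only on the element of $H$ that the word represents. By (a), it is preserved by rotation.

Let $m(g)$ be the largest number of folds of a closed walk for $g$. If $\ell(sgs)=\ell(g)-2$, then $T_g$ rotates to $T_{sgs}+\xi T_{sg}$. So $m(g)=\max(m(sgs),m(sg)+1)$, and $g$ is good if a term attaining the maximum is good. By Lemma~\ref{end}, $m(w\s)\le\deg\psi(T_{w\s})=\ell_I(\underline p)+\ell(u)$.

On the other hand, $a\mathfrak a\subset A_1$ is on the positive side of its $J$-walls. So it starts a closed walk for $u\phi$ with $\ell(u)$ folds. Hence $m(w\s)=\ell_I(\underline p)+\ell(u)$, the end point is good, and the maximum is attained along each edge of $\underline p$. So $w\s$ is good, and (2) follows from (a).
\end{proof}

\subsection{An induced Steinberg module}

\begin{lemma}\label{St}
Let $z_1,\dots,z_d\in W$ have supports that cover $\BS$, let $\mu_1,\dots,\mu_d\in Q^\vee$ be dominant, and let $\al=\al_i$ be a simple root. For the standard orientation, a walk for $z_1t^{\mu_1}\cdots z_dt^{\mu_d}$ from $a\in W_a$ to a translate of $a$ with $l=\sum\ell(z_k)$ folds has a step at an $\{i\}$-hyperplane.
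\end{lemma}

\begin{proof}
Put $\xi=\bq-\bq^{-1}$ and $W_1=W_{a,\{i\}}$. Let $\mathcal V$ have basis $W_1\backslash W_a$. Let $T_s$ act by $-\bq^{-1}$ when the $s$-wall is an $\{i\}$-hyperplane, and by the standard rule otherwise. This is a module for the Hecke algebra of $W_a$. Indeed, it is the quotient of the module of \S\ref{s:walks} for $L=\{i\}$ by $\mathbf e_{na}\mapsto(-\bq^{-1})^{\ell(n)}W_1a$, where $n\in W_1$ and $a\mathfrak a$ lies in the strip containing $p_0$.

Translations make $\mathcal V$ a free module over the group ring of the lattice $Q^\vee/\BZ\al^\vee$, with basis $\{v\in W:v^{-1}\al>0\}$. Extend scalars to the fraction field, and let $\deg$ be the degree in $\bq$. Put $h=\prod_kT_{z_k}T_{t^{\mu_k}}$.

A fold in a translation part lowers $\ell(v)$. A letter of $z_k$ either gives a fold or raises $\ell(v)$ by at most one. So each walk contributing to $\tr(h)$ has at most $l$ folds. The coefficient of $\bq^l$ in $\tr(h)$ is therefore a sum of monomials with coefficient $+1$, one for each walk with $l$ folds and no step at an $\{i\}$-hyperplane. It suffices to show that $\deg\tr(h)<l$.

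Let $\Theta_\lambda$ be the Bernstein elements, so that $\Theta_\lambda=T_{t^\lambda}$ for dominant $\lambda$. They act triangularly, with diagonal entries
\[\chi_v(\lambda)=(-\bq^{-1})^{\la v\lambda,\al\ra}e^{v\lambda}.\]
The characters $\chi_v$ for $v\in W$ are distinct, so there is a basis of eigenvectors. Put
\[f_j=\frac{\xi}{1-\Theta_{-\al_j^\vee}},\qquad R_j=T_{s_j}-f_j.\]
By \cite[\S\S3,5]{Lu}, the $R_j$ satisfy the braid relations, $R_j$ sends the $\chi_v$-eigenspace to the $\chi_{vs_j}$-eigenspace, and $R_j^2=1+f_j(\xi-f_j)$.

Put $\beta=v^{-1}\al>0$ and $n=\la\al_j^\vee,\beta\ra$. On the $\chi_v$-eigenline we have
\[\deg T_{t^{\mu_k}}\le0,\qquad\deg f_j=1-\max(0,n),\qquad\deg R_j^2\le\max(0,2-|n|).\]
Expand each letter of the $z_k$ as $R_j+f_j$. In a term contributing to the trace, the letters $R_j$ form a closed gallery in $W$. By braid moves and deletion of squares, their product is a product of values of the $R_j^2$, one for each pair of crossings of the same wall of the Weyl chambers.

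So every term has degree at most $l$. Equality requires $n=0$ at each $R_j$ and $n\le0$ at each $f_j$. Then $\beta$ is constant, and $\la\al_j^\vee,\beta\ra\le0$ for all $j\in\BS$. No positive root has this property.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(2)}
Put $z=\eta_\s(w)$. Conjugating successively by the letters of $\s^{-1}(y)$ leads from $zt^\mu\s$ to $w\s$ without ever increasing the length (cf.\ \cite[\S7]{HNY}). So a reduction tree of $w\s$ can be attached to one of $zt^\mu\s$ by edges of type II. By \S\ref{s:tree}(a), we may assume $w=zt^\mu$.

Suppose that some $Z\in\Sigma$ has $\ind(Z)>1$. Proposition~\ref{strip} gives a closed walk for $z\cdot t^\mu\s$ with $\ell(z)-\de(b)$ folds and no step at an $L_1$-hyperplane. By the estimates in \S\S\ref{s:transl}--\ref{s:proof1}, which hold for any frame, its $t^\mu$-part is full. Thus it has $\de(b)$ mirror crossings, and every change of label in that part is a cover. Some orbit $\CO\subseteq L$ occurs in no mirror crossing. By \eqref{mono} and Proposition~\ref{strip}(1), $\CO\subseteq L_1$. Fix $i\in\CO$.

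Choose $M$ with $Mp_0,M\mu\in Q^\vee$. Replace the hyperplanes by the finer family $\{\al=k/M\}$, which contains the mirrors, and take $p$ small compared with $1/M$. The folded line $\delta^+$, preceded by the $z$-part at its initial vertex, is a walk for the standard orientation of this finer family. It has $\ell(z)$ folds, since the mirror crossings have become folds.

Let $d$ be the order of $\s$. Concatenate the images of this walk under the first $d$ powers of $p'\mapsto p_0+\nu_b+\s(p'-p_0)$. The resulting walk has $d\ell(z)$ folds, and it ends at the translate of its start by $d\nu_b$.

None of its folds has root $\al_i$, and no step of its $z$-parts is at a hyperplane of direction $\al_i$. So $\sgn_i$ never changes from $-$ to $+$. Being periodic, it is constant. Hence $\al_i$ is monotone along the limit of the broken line as $p\to0$. As $\la\nu_b,\al_i\ra=0$, it is constant there.

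Each translation part therefore starts and ends close to one fixed hyperplane of direction $\al_i$, on the side given by $\sgn_i$. Since $\al_i$ is monotone along that part, it meets no hyperplane of this direction. After rescaling by $M$, this contradicts Lemma~\ref{St} for $z_k=\s^{k-1}(z)$ and $\mu_k=M\s^{k-1}(\mu)$. \qed

\subsection{Below the virtual dimension}

\begin{corollary}\label{deep}
Suppose that $\la\mu,\al_i\ra\ge\ell(w_0)+2$ for all $i$. Then, for every $w\in Wt^\mu W$ and every $b$, the top-dimensional components of $X_w(b)$ have special stabilizers. The number of their orbits is the leading coefficient of $\psi(T_{w\s})$.
\end{corollary}

\begin{proof}
Use a generic segment from near $0$ to near $x\mu$. Along any walk, every root changes at speed greater than $\ell(w_0)+1$. By \S\ref{s:labels}(a), the walk has a straight piece of duration at least $1/(\ell(w_0)+1)$. So it meets a hyperplane of every direction. Now apply Proposition~\ref{strip} and Theorem~\ref{walks}.
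\end{proof}

\section{Some special cases}

\subsection{The longest element}
For $w=w_0t^\mu$, the operator $D_w$ sends every $v$ to $1$, and $U_{\pi^\natural}(1)\ne0$. So each trace equals $1$, and $N(w,b)=\sharp B(\mu,b)$. By \cite[Proposition 2.4.10]{HZZ}, the top-dimensional components of $X_w(b)$ correspond to those of $X_\mu(b)$. We recover the numerical Chen--Zhu conjecture, which was not used above.

\subsection{Regular coweights}
Let $\mu$ be regular. Write the first and last velocities of $\pi^\natural$ as $v_{\rm in}\mu$ and $v_{\rm fin}\mu$. Then $U_{\pi^\natural}(v)=v_{\rm in}$ for $v\le v_{\rm fin}$. Let $*$ denote the Demazure product. Since $D_s^+(v)\le v'$ if and only if $v\le v'*s$, we get
\[N(xt^\mu,b)=\sharp\{\pi\in B(\mu,b):v_{\rm in}\le\s^{-1}(v_{\rm fin})*x\}.\]

\begin{corollary}\label{converse}
Let $\mu$ be regular, let $x\in W$ have full $\s$-support, and let $[b]\in B(\bG,\mu)$ be Hodge--Newton indecomposable. Then $\bJ_b(F)$ acts transitively on the components of $X_{xt^\mu}(b)$ if and only if $x$ is a $\s$-Coxeter element.
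\end{corollary}

\begin{proof}
Sufficiency is proved in \cite{HNY}. For the converse, the identity $D_{xt^\mu}=\sum_{z\le x}D_{t^\mu\s(z)}$ in the $0$-Hecke algebra gives
\[N(xt^\mu,b)=\sum_{z\le x}N(t^\mu\s(z),b).\]
All the terms are nonnegative. By \cite{HNY}, those with $z$ a $\s$-Coxeter element are positive.

If $x$ is not $\s$-Coxeter, its reduced word contains either two distinct letters from one orbit, or two equal letters separated by a letter that does not commute with them. In both cases two distinct $\s$-Coxeter elements lie below $x$. So $N(xt^\mu,b)\ge2$.
\end{proof}

\subsection{A singular coweight}
Let $\bG=\mathrm{PGL}_4$, $\mu=(1,1,0,0)$ and $w=s_2s_1s_3s_2t^\mu$, and let $b$ be basic. Then $B(\mu,b)$ consists of the straight path to $(0,1,0,1)$, and $(c_1,c_2,c_3)=(\frac12,0,\frac12)$. The path $\pi^\natural$ has velocities $(0,1,0,1)$ and $(1,0,1,0)$.

The map $D_wU_{\pi^\natural}$ takes its nonzero values in $\{1,s_1,s_3,s_1s_3\}$. It fixes $1$ and $s_1s_3$, and it exchanges $s_1$ and $s_3$. So $X_w(b)$ has two orbits of components, although $\dim V_\mu(\lambda_b)=1$. Thus for singular $\mu$ the orbits cannot in general be indexed by a subset of $B(\mu,b)$.

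\end{document}
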